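\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bW}{\overline{W}}
\newcommand{\bU}{\overline{U}}
\newcommand{\bmu}{\overline{\mu}}
\newcommand{\uP}{\underline{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
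\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{estimate}{Estimate}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Pointwise error bounds for degenerate parabolic equations]
{Pointwise error bounds for monotone methods for degenerate
convection-diffusion equations in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study semi-discrete monotone finite volume methods, upwind difference methods among them, for strongly degenerate convection-diffusion equations in $\R^d$. For every bounded initial function we prove that the numerical solution lies pointwise between two entropy solutions, up to an arbitrary power of the mesh size $h$. Their initial data are the infimum and the supremum of the given data over balls of radius $\mathcal{O}(h^{1/2}\abs{\log h}^{3/4})$. For conservation laws the radius is $\mathcal{O}(h^{1/2}\abs{\log h}^{1/2})$, which is optimal. These bounds come from a one-sided estimate with an exponentially small right-hand side. It holds on shape regular unstructured meshes, and it also contains the optimal $L^1$ rate $h^{1/2}$ for $BV$ data. The proof compares the numerical solution with the local quantiles of a regularized solution.
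\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Convection-diffusion equations in which the diffusion switches off on whole intervals of states model sedimentation, two-phase flow and phase change. Their solutions contain shocks and free boundaries, and a computation is often made in order to find these. An error estimate in $L^1$ controls neither the error at a given point nor the position of a weak front. Our aim is an estimate that gives pointwise information as well.

We consider the Cauchy problem
\begin{equation}\label{eq:CD}
\begin{cases}
\cL u:=\partial_tu+\nabla\cdot f(u)-\Delta A(u)=0,& t>0,\ x\in\R^d,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u_0$ is bounded and
\begin{equation}\label{eq:fA}
\text{$f:\R\to\R^d$ and $A:\R\to\R$ are Lipschitz, and $A$ is nondecreasing.}
\end{equation}
Only the values of $f$ and $A$ on the convex hull of the range of $u_0$ matter, so locally Lipschitz functions are included. Since $A$ may be constant on intervals, \eqref{eq:CD} has to be understood in the entropy sense. Well-posedness is due to Kru\v{z}kov \cite{Kruzkov} for $A\equiv0$ and to Carrillo \cite{Carrillo} in general; see also \cite{KR2003,EJ2014}. We write $u(t)=S_tu_0$ for the entropy solution.

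Monotone difference and finite volume methods converge to $u$ \cite{EK2000,EGHM2002}. For $u_0\in BV$ one asks for a bound
\begin{equation}\label{eq:rate}
\norm{u_h(t)-u(t)}_{L^1}\le Ch^{\gamma},
\end{equation}
where $u_h$ is the numerical solution and $h$ is the mesh size. For conservation laws on Cartesian grids, Kuznetsov \cite{Kuznetsov} proved \eqref{eq:rate} with $\gamma=1/2$, which is sharp \cite{TT1995}. On unstructured meshes his method gives $\gamma=1/4$ \cite{CCL1994,Vila1994,Chainais1999}, and $\gamma=1/2$ was obtained for linear transport in \cite{MV2007,DL2011}. With degenerate diffusion, the rates $1/11$ and $1/3$ were proved for $d=1$ in \cite{KKR2012} and \cite{KRS2014}. The work closest to ours is that of Karlsen, Risebro and Storr{\o}sten \cite{KRS2016}. They prove \eqref{eq:rate} locally, with $\gamma=2/(19+d)$, for semi-discrete methods on Cartesian grids with numerical fluxes that split.

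Much less is known about pointwise errors. For linear transport with Lipschitz data, the upwind method converges uniformly with every order below $1/2$ \cite{Merlet2007,DL2011}. For convex conservation laws in one dimension there are local bounds based on one-sided Lipschitz stability \cite{NT1992,TT1999}. We know of no pointwise bound for \eqref{eq:CD} under the assumption \eqref{eq:fA} alone.

Since $u$ may jump, $u_h$ need not be uniformly close to $u$. We enclose it instead between two exact solutions. For $r>0$ let
\[
u_0^{[r]}(x)=\esssup_{\abs{y}<r}u_0(x+y),\qquad
u_0^{[-r]}(x)=\essinf_{\abs{y}<r}u_0(x+y).
\]
Our main estimate (Theorem \ref{thm:main}) says that for all $\lambda\ge1$ and $t\le T$,
\begin{equation}\label{eq:intro1}
\bigl\|\bigl(u_h(t)-S_tu_0^{[r]}\bigr)^+\bigr\|_{L^1}\le e^{-\lambda}\bigl\|u_0^{[r]}-u_0\bigr\|_{L^1},
\qquad r=C\bigl(\lambda h+\lambda^{3/4}h^{1/2}\bigr),
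\end{equation}
together with the corresponding bound from below. The choice $\lambda=1$ gives \eqref{eq:rate} in $L^1(\R^d)$ with $\gamma=1/2$. The choice $\lambda\sim\abs{\log h}$ gives, for all bounded data and all $n$, the pointwise bound (Theorem \ref{thm:point})
\begin{equation}\label{eq:intro2}
S_tu_0^{[-r]}-Ch^n\le u_h(t)\le S_tu_0^{[r]}+Ch^n,\qquad r=Ch^{1/2}\abs{\log h}^{3/4}.
\end{equation}
The two barriers depend on the mesh and the numerical flux only through $r$. From \eqref{eq:intro2} we deduce bounds on the position of fronts, a maximum norm estimate, and a rate of convergence almost everywhere. If $A\equiv0$, the exponent $3/4$ can be replaced by $1/2$, and the result is then optimal. We do not know whether this can be done for general $A$.

We now describe the proof. After a change of scale the expected error has unit length, $\abs{f'}\le1$, $A'\le1/h$, and the time interval has length $\lambda/h$. Let $v$ solve \eqref{eq:CD} with a small nonlocal viscosity in $(t,x)$ added, and let $\rho$ be a kernel with exponential tails. We use a one-sided version of Kuznetsov's functional,
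\begin{equation}\label{eq:Theta}
\Theta(t)=\int_{\R^{d+1}}\rho(\xi)\,\bigl\|\bigl(u_h(t)-v(t+\xi_0,\cdot+\hat\xi)\bigr)^+\bigr\|_{L^1}\,d\xi,
\qquad \xi=(\xi_0,\hat\xi).
\end{equation}
Kuznetsov's method bounds the growth of such a functional by an additive term involving the total variation. We show instead that $\Theta$ grows at most by a factor $Ce^{Cht}$. If $v$ starts above the translates of the data by vectors shorter than $r$, then $\Theta$ is initially exponentially small in $r$, and \eqref{eq:intro1} follows.

To bound the growth, let $U(t,x,z)$ be the quantile of order $e^z$ of $v$ with respect to the weight $\rho$ centred at $(t,x)$. Then $\Theta=\iint e^z(u_h-U)^+\,dz\,dx$. The function $U$ increases in $z$, and
\[
\cL U+\mathcal{O}(h)\,\partial_zU=e^{-z}\partial_z(e^z\mu),\qquad
\mu\ge\Lambda\bigl(U(z+\Lambda h)-U(z-\Lambda h)\bigr),
\]
where the constant $\Lambda$ is as large as we please. The lower bound on $\mu$ comes from an isoperimetric inequality. In a cell $K$ the difference $u_K-U$ changes sign at one level $z_K$, and the right-hand side contributes the negative term $-e^{z_K}\mu(z_K)$ to $\Theta'$. The face between $K$ and $L$ contributes an integral over the levels between $z_K$ and $z_L$. By monotonicity of the method this integral has a good sign, apart from layers of width $\mathcal{O}(h)$ at its ends, and these are absorbed by $\mu$. We need neither a discrete chain rule nor a bound on the variation of $u_h$.

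Several ingredients have precedents. Suprema over balls are classical barriers in free boundary problems \cite{Caffarelli1987}. Ordered families of entropy solutions are the basis of \cite{Brenier2009}. Absorbing consistency errors in the numerical dissipation is central to \cite{MV2007}, and \eqref{eq:intro1} is a nonlinear counterpart of the concentration inequality used in \cite{DL2011}. Shifts in time are handled by the ideas of \cite{CG1999,ACJ2014}.

Section \ref{sec:entropy} collects facts about entropy solutions. The method and the results are stated in Section \ref{sec:method}. Section \ref{sec:quantile} develops the quantile formulation, and Section \ref{sec:proof} proves the main estimate. Its consequences are derived in Section \ref{sec:consequences}. Appendix \ref{app} records the basic properties of the method.

\section{Entropy solutions and their translates}\label{sec:entropy}

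We write $\norm{\cdot}_1$ for the norm of $L^1(\R^d)$, and we fix numbers $b\ge\Lip(f)$ and $a\ge\Lip(A)$.

\begin{definition}
An \emph{entropy solution} of \eqref{eq:CD} is a bounded function $u\in C([0,\infty);L^1_{\mathrm{loc}}(\R^d))$ with $u(0)=u_0$ and $\nabla A(u)\in L^2_{\mathrm{loc}}$ such that, for all $k\in\R$,
\[
\partial_t\abs{u-k}+\nabla\cdot\bigl[\operatorname{sign}(u-k)(f(u)-f(k))\bigr]-\Delta\abs{A(u)-A(k)}\le0
\]
in the sense of distributions.
\end{definition}

The first part of the next lemma is found in \cite{Carrillo,KR2003,EJ2014}. The bound \eqref{eq:timemod} follows from \cite{CG1999} by rescaling time, and is stated in \cite[Section 3]{ACJ2014}.

\begin{lemma}\label{lem:known}
For $u_0\in L^\infty(\R^d)$ there is a unique entropy solution $S_tu_0$. The map $S_t$ preserves order, commutes with translations, and is a contraction in $L^1$ on $L^1\cap L^\infty$. If $u_0\in L^1\cap L^\infty\cap BV$, then $\abs{S_tu_0}_{BV}\le\abs{u_0}_{BV}$ and
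\begin{equation}\label{eq:timemod}
\norm{S_tu_0-S_su_0}_1\le C(d)\abs{u_0}_{BV}\bigl(b\abs{t-s}+\sqrt a\,|\sqrt t-\sqrt s|\bigr).
\end{equation}
\end{lemma}

By compactness and uniqueness, the solutions with given data in $L^1\cap L^\infty$ converge in $C([0,T];L^1_{\mathrm{loc}})$ when $f$ and $A$ converge locally uniformly with bounded Lipschitz constants.

We call $f$ and $A$ \emph{regular} if they are smooth, all their derivatives are bounded, $f(0)=0$, $A(0)=0$ and $\inf A'>0$. In this case, let $\gamma\ge0$ and let $q$ be bounded and Lipschitz. For smooth data with bounded derivatives, the Cauchy problem for $\cL v+\gamma v=q$ has a classical solution. If $v$ is bounded, so are $\partial_tv$, $\nabla v$ and $\nabla^2v$ \cite[Chapter V]{LSU}. Two integrable solutions satisfy Kato's inequality
\begin{equation}\label{eq:kato}
\frac{d}{dt}\norm{(v_1-v_2)^+}_1+\gamma\norm{(v_1-v_2)^+}_1\le\norm{(q_1-q_2)^+}_1 .
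\end{equation}

Note that $(g^{[r]})^{[s]}=g^{[r+s]}$, and that $g(\cdot+y)\le g^{[r]}$ a.e.\ if $\abs y<r$. Let $\varrho_s$ be a standard mollifier supported in the ball of radius $s$.

\begin{lemma}\label{lem:between}
Let $u_0,w_0\in L^1\cap L^\infty$ satisfy $u_0^{[r]}\le w_0$, and put $\cN=\norm{w_0-u_0}_1$. For $i=1,2,3$ the function $g_i=\varrho_{r/16}*u_0^{[ir/4]}$ is smooth with bounded derivatives, and
\[
u_0^{[(4i-1)r/16]}\le g_i\le u_0^{[(4i+1)r/16]},\qquad \norm{\nabla g_i}_1\le C(d)\,\cN/r .
\]
\end{lemma}

\begin{proof}
The first claim follows from inclusions of balls. For the second, write $\nabla g_i(x)=\int\nabla\varrho_{r/16}(y)\bigl(u_0^{[ir/4]}(x-y)-u_0(x)\bigr)\,dy$. For a.e.\ $x$ the difference lies between $0$ and $(w_0-u_0)(x)$.
\end{proof}

The next lemma trades a shift in time for a dilation of the data.

\begin{lemma}\label{lem:shift}
Let $f,A$ be regular, and let $u_0,w_0,\cN$ be as in Lemma \ref{lem:between}, with $r\ge4$. Then, for $s,t\ge0$ and with $C=C(d)$,
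\[
\norm{(S_su_0-S_tw_0)^+}_1\le C\cN\exp\bigl(b\abs{t-s}+Ca(\sqrt t-\sqrt s)^2-r/8\bigr).
\]
\end{lemma}

\begin{proof}
For $0\le\theta\le1$ put $u=(S_{\theta s}u_0)(x)$ and $w=(S_{\theta t}g_2)(y)$. With $\mathcal M=\sqrt s\,\nabla_x+\sqrt t\,\nabla_y$ we have
\[
\partial_\theta(u-w)+(s\nabla_x+t\nabla_y)\cdot(f(u)-f(w))=\mathcal M\cdot\mathcal M\,(A(u)-A(w)).
\]
Multiply by $\one_{u>w}$, use Kato's inequality for $\mathcal M\cdot\mathcal M$, and integrate against $\psi(x-y)$, where $\psi(x)=\exp(-\sqrt{1+\abs x^2})$. Since $\abs{\nabla\psi}\le\psi$ and $\abs{\Delta\psi}\le C\psi$, the quantity
\[
Q(\theta)=\int\psi(y)\norm{(S_{\theta s}u_0-S_{\theta t}g_2(\cdot+y))^+}_1\,dy
\]
satisfies $Q(1)\le\exp\bigl(b\abs{t-s}+Ca(\sqrt t-\sqrt s)^2\bigr)Q(0)$. The computation is made for smooth $u_0$, and the inequality extends by density.

For $\abs y<r/4$ we have $u_0\le g_2(\cdot+y)\le w_0$. Hence $\norm{(S_su_0-S_tw_0)^+}_1\le CQ(1)$, and
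\[
Q(0)\le\int_{\abs y\ge r/4}\psi(y)\abs y\norm{\nabla g_2}_1\,dy\le C\cN e^{-r/8}.\qedhere
\]
\end{proof}

\section{Finite volume method and main results}\label{sec:method}

A mesh is a locally finite partition of $\R^d$, up to a null set, into bounded open convex polytopes $K$. Each has a diameter $h_K$ and a marked point $x_K\in\overline K$. We assume that $h:=\sup h_K<\infty$ and $\inf h_K>0$. Two cells $K,L$ are neighbours if $\sigma_{KL}=\partial K\cap\partial L$ has positive surface measure. The unit normal pointing from $K$ to $L$ is $\bn_{KL}$.

\begin{definition}[Admissible mesh]
Let $0<\vartheta<1$. The mesh is \emph{admissible} if
\begin{itemize}
\item[(M1)] each cell $K$ contains a ball of radius $\vartheta h_K$;
\item[(M2)] $x_L-x_K=d_{KL}\bn_{KL}$ with $\vartheta h_K\le d_{KL}\le h_K/\vartheta$, for all neighbours $K,L$.
\end{itemize}
If $A\equiv0$, only (M1) is required.
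\end{definition}

By convexity, (M1) implies $h_K\abs{\partial K}\le d\abs K/\vartheta$. Condition (M2) is the usual orthogonality condition for two-point fluxes \cite{EGH}. It holds for Cartesian grids and for Voronoi meshes of uniformly separated, relatively dense sets.

\begin{definition}[Numerical flux]
A \emph{monotone numerical flux} is a family of functions $F_{KL}(k,l)$, nondecreasing in $k$, nonincreasing in $l$ and Lipschitz in each variable with constant $b$, such that
\[
F_{KL}(k,k)=f(k)\cdot\bn_{KL},\qquad F_{KL}(k,l)=-F_{LK}(l,k).
\]
\end{definition}

Put $G_{KL}(k,l)=F_{KL}(k,l)-(A(l)-A(k))/d_{KL}$, where the last term is omitted if $A\equiv0$. The method is
\begin{equation}\label{eq:scheme}
\abs K\frac{du_K}{dt}+\sum_L\abs{\sigma_{KL}}G_{KL}(u_K,u_L)=0 .
\end{equation}
We set $u_h(t,x)=u_K(t)$ for $x\in K$. Unless stated otherwise, $u_h(0)=\Pi u_0$, where $\Pi$ is the projection onto cell averages. On a Cartesian grid \eqref{eq:scheme} is the difference method of \cite{KRS2016}, but we do not require the flux to split.

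Throughout this section we assume \eqref{eq:fA}, an admissible mesh and a monotone numerical flux.

\begin{theorem}\label{thm:main}
There is a constant $C=C(d,\vartheta)$ with the following property. Let $u_0\in L^1(\R^d)\cap L^\infty(\R^d)$, $t\ge0$, $\lambda\ge1$ and
\[
r\ge r_\lambda(t):=C\Bigl(\lambda h+(\lambda hbt)^{1/2}+\lambda^{3/4}h^{1/2}(at)^{1/4}\Bigr).
\]
Then
\begin{align*}
\bigl\|\bigl(u_h(t)-S_tu_0^{[r]}\bigr)^+\bigr\|_1&\le e^{-\lambda}\bigl\|u_0^{[r]}-u_0\bigr\|_1,\\
\bigl\|\bigl(S_tu_0^{[-r]}-u_h(t)\bigr)^+\bigr\|_1&\le e^{-\lambda}\bigl\|u_0-u_0^{[-r]}\bigr\|_1 .
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:point}
Let $T>0$ and $n\ge1$. There are $C,h_1>0$, depending only on $d,\vartheta,a,b,T,n$, with the following property. Suppose $h\le h_1$ and $h_K\ge h^n$ for all $K$. Let $u_0\in L^\infty(\R^d)$ and $M=\esssup u_0-\essinf u_0$. Then for $0\le t\le T$,
\[
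S_tu_0^{[-r_h]}-Mh^n\le u_h(t)\le S_tu_0^{[r_h]}+Mh^n\qquad\text{a.e.\ in }\R^d,
\]
where $r_h=Ch^{1/2}\abs{\log h}^{3/4}$. If $A\equiv0$, one can take $r_h=Ch^{1/2}\abs{\log h}^{1/2}$.
\end{theorem}

The case $\lambda=1$ of Theorem \ref{thm:main} improves the rate $2/(19+d)$ of \cite{KRS2016} to $1/2$.

\begin{corollary}\label{cor:L1}
For $u_0\in L^1\cap L^\infty$ and $t\ge0$,
\[
\norm{u_h(t)-u(t)}_1\le C(d)\sup_{\abs y\le r_1(t)}\norm{u_0(\cdot+y)-u_0}_1 .
\]
If $u_0\in BV$, the right-hand side is at most $C(d,\vartheta)\abs{u_0}_{BV}\bigl(h+h^{1/2}(bt+\sqrt{at})^{1/2}\bigr)$.
\end{corollary}

In the following cases the barriers in Theorem \ref{thm:point} can be compared with $u$ itself.

\begin{corollary}\label{cor:point}
Assume the hypotheses of Theorem \ref{thm:point}, and let $t\le T$.
\begin{itemize}
\item[(i)] Suppose there is $\mathbf e\in\R^d$ such that $u_0(\cdot+sy)\ge u_0$ whenever $s>0$ and $\abs{y-\mathbf e}<1$. Then, for a.e.\ $x$,
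\[
u(t,x-r_h\mathbf e)-Mh^n\le u_h(t,x)\le u(t,x+r_h\mathbf e)+Mh^n .
\]
\item[(ii)] If $A\equiv0$, and $u_0$ and $f'$ are Lipschitz with $T\,\Lip(u_0)\Lip(f')<1$, then
\[
\norm{u_h(t)-u(t)}_{L^\infty}=\mathcal O\bigl(h^{1/2}\abs{\log h}^{1/2}\bigr).
\]
\item[(iii)] Suppose $u_0\in L^1$ and $\|u_0^{[r]}-u_0^{[-r]}\|_1=\mathcal O(r)$ as $r\to0$. Take any sequence of meshes and numerical fluxes as in Theorem \ref{thm:point}, with sizes $h^{(i)}\le h$ and solutions $u^{(i)}$. Then on every ball $B$,
\[
\Bigl\|\sup_i|u^{(i)}(t)-u(t)|\Bigr\|_{L^1(B)}=\mathcal O\bigl(h^{1/2}\abs{\log h}^{3/4}\bigr).
\]
If $h^{(i)}\to0$, then $|u^{(i)}-u|(t,x)=\mathcal O\bigl((h^{(i)})^{1/2}|\log h^{(i)}|^{2}\bigr)$ for a.e.\ $x$.
\end{itemize}
\end{corollary}

Part (i) covers monotone data in one dimension, planar fronts, and jumps across Lipschitz graphs. It places every level set of $u_h$ within $\mathcal O(r_h)$ of the corresponding level sets of $u$, shocks and free boundaries included. The hypothesis in (iii) holds for compactly supported piecewise Lipschitz data with Lipschitz interfaces, and for integrable $BV$ data when $d=1$.

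\begin{remark}[Optimality]
Take $d=1$, $f(u)=u$, $A\equiv0$, $u_0=\one_{x<0}$, and the upwind flux on the cells $(jh,(j+1)h)$. Then $u_j(1)=\mathbb P(N>j)$, where $N$ is a Poisson variable with mean $1/h$, while $S_1u_0^{[r]}=\one_{x<1+r}$. Let $r\le\eps h^{1/2}\abs{\log h}^{1/2}$. By Cram\'er's theorem \cite[Section XVI.7]{Feller}, for small $h$ we have $u_h(1)\ge h^{\eps^2}$ on the first cell to the right of $1+r$. So the order of $r_h$ in Theorem \ref{thm:point} cannot be improved when $A\equiv0$. For general $A$ it is optimal up to the factor $\abs{\log h}^{1/4}$. The rate in Corollary \ref{cor:L1} is optimal by \cite{TT1995}.
\end{remark}

\section{Quantile formulation}\label{sec:quantile}

\subsection{Normalization and an isoperimetric inequality}
Until Subsection \ref{sec:conclude} we work under the following assumptions, which will be arranged by approximation and scaling.
\begin{itemize}
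\item[(N1)] $f$ and $A$ are regular, $b=1$ and $A'\le1/h$.
\item[(N2)] Either (M2) holds, or else $A'\le h^2$ and the term containing $A$ is omitted from $G_{KL}$.
\end{itemize}
Points of space-time are written $X=(t,x)$, $Y$ or $\xi=(\xi_0,\hat\xi)$. The gradient in $X$ is $D$, and $g^\xi=g(\cdot+\xi)$. Put $\langle X\rangle=\sqrt{1+\abs X^2}$, and let $\rho$ be the probability density on $\R^{d+1}$ proportional to $e^{-\langle X\rangle}$. Then $\abs{D\rho}\le\rho$ and $\abs{D^2\rho}\le C\rho$. We write $\rho_X(E)=\int_E\rho(X-Y)\,dY$.

Let $J_\ell$ be the uniform probability density on the ball of radius $\ell$ in $\R^{d+1}$, and put
\[
I_\ell(E,E')=\iint\rho(X-Y)J_\ell(\zeta)\one_E(Y)\one_{E'}(Y+\zeta)\,d\zeta\,dY .
\]

\begin{lemma}\label{lem:iso}
There is $\iota=\iota(d)\in(0,1)$ such that the following holds for $0<\ell\le1$. If $E\subset E'$ and $\rho_X(E')\le\min\{3/4,e^{\iota\ell}\rho_X(E)\}$, then
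\[
\min\{I_\ell(E,E'^c),I_\ell(E'^c,E)\}\ge\iota\ell\,\rho_X(E').
\]
\end{lemma}

\begin{proof}
Take $X=0$. Since $\rho$ is log-concave, it satisfies Cheeger's inequality \cite{Bobkov1999}: $\int\abs{g-\int g\rho}\rho\le C\int\abs{Dg}\rho$ for bounded smooth $g$. Let $g$ be the mollification of $\one_E$ at scale $\ell$. Then
\[
\int\bigl(\abs{g-\one_E}+\ell\abs{Dg}\bigr)\rho\le C\bigl(I_\ell(E,E^c)+I_\ell(E^c,E)\bigr).
\]
Interchanging the arguments of $I_\ell$ changes its value at most by a factor $e$, because $J_\ell$ is even and $\abs{D\log\rho}\le1$. With $p=\rho_0(E)\le3/4$ we obtain
\[
p/2\le\int\abs{\one_E-p}\rho\le C\ell^{-1}I_\ell(E,E^c).
\]
On the other hand, $I_\ell(E,E'\setminus E)\le e\rho_0(E'\setminus E)\le2e\iota\ell p$. Subtract, and choose $\iota$ small.
\end{proof}

Let $\Lambda\ge100$ be a constant to be chosen, and set
\[
\delta=\Lambda h,\qquad\ell=8\delta/\iota,\qquad J=J_\ell .
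\]
We assume that $h$ is small in terms of $d$, $\vartheta$ and $\Lambda$. Constants $C$, and those implied by $\mathcal O(\cdot)$, depend only on $d$ and $\vartheta$. Constants $C_\Lambda$ may also depend on $\Lambda$.

Let $v:\R^{d+1}\to\R$ be bounded and Lipschitz, with $\nabla^2v$ bounded, and assume that
\begin{equation}\label{eq:v}
\cL v=h^{-1}(J*v-v)+\Sigma,\qquad \sup_t\bigl(\norm{v(t)}_1+\norm{\Sigma(t)}_1\bigr)<\infty .
\end{equation}

\subsection{The equation for the quantiles}
The sets
\[
\{v<k\}\cup\{Y:\ v(Y)=k,\ Y_0<\theta\},\qquad k\in\R,\ \theta\in[-\infty,\infty],
\]
are totally ordered by inclusion, and their $\rho_X$-measures take all values in $(0,1)$. For $z<0$ let $E_{X,z}$ be one with measure $e^z$, and let $U(X,z)$ be the corresponding $k$. The set is unique up to a null set, and $k$ is unique because $v$ is continuous. The function $U$ is nondecreasing in $z$, and for continuous $g$,
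\[
\cI_g(X,z):=\int_{-\infty}^ze^sg(U(X,s))\,ds=\int_{E_{X,z}}\rho(X-Y)g(v(Y))\,dY .
\]
Define $W=A(U)$ and
\begin{gather*}
c(X,z)=(c_0,\hat c)=e^{-z}\int_{E_{X,z}}D\rho(X-Y)\,dY,\\
\Psi(X,k)=\int\rho(X-Y)(k-v(Y))^+\,dY=\int_{-\infty}^0e^z(k-U(X,z))^+\,dz .
\end{gather*}

\begin{lemma}\label{lem:geometry}
For $z\le\log(3/4)$ the functions $U$ and $c$ are Lipschitz, with $\abs c\le1$ and $\Lip(c)\le C$. Moreover,
\begin{gather}
U(X,z-\abs{X-X'})\le U(X',z)\le U(X,z+\abs{X-X'}),\label{eq:cone}\\
DU=-c\,U_z,\qquad \nabla^2W=\partial_z(\hat c\otimes\hat c\,W_z)+\mathcal O(W_z).\label{eq:transport}
\end{gather}
Here \eqref{eq:cone} is claimed where its terms are defined, and the last identity holds in the sense of distributions.
\end{lemma}

\begin{proof}
Translating $v$ shows that $U$ is Lipschitz in $X$. By Lemma \ref{lem:iso}, for each small $\ell'$ there are $Y\in E_{X,z}$ and $Y'\notin E_{X,z+\iota\ell'}$ with $\abs{Y-Y'}\le\ell'$. Hence $U(X,z+\iota\ell')-U(X,z)\le\ell'\,\Lip(v)$.

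Fix $E=E_{X,z}$, and put $Z(X')=\log\rho_{X'}(E)$. Then $\abs{DZ}\le1$, $\abs{D^2Z}\le C$, and
\[
U(X',Z(X'))=U(X,z),\qquad c(X',Z(X'))=DZ(X').
\]
This gives \eqref{eq:cone}, the bound $\abs c\le1$, and $DU=-cU_z$. Since the sets are nested, $\abs{c_z}\le2$, and therefore $\Lip(c)\le C$. Finally, for the Lipschitz functions $c_i$ and $W$,
\[
\partial_j\partial_iW=-\partial_j(c_iW_z)=-\partial_z(c_i\partial_jW)-\partial_jc_i\,W_z+\partial_zc_i\,\partial_jW .
\]
It remains to insert $\partial_jW=-c_jW_z$.
\end{proof}

\begin{lemma}\label{lem:equation}
There are a number $0\le\kappa\le C_\Lambda h$ and a locally bounded function $\mu(X,z)$ such that, for $z\le\log(2/3)$,
\begin{gather}
e^z\mu=\partial_t\cI_{\mathrm{id}}+\nabla\cdot\cI_f-\Delta\cI_A+\kappa\Psi(X,U)+\rho*\abs\Sigma,\label{eq:mudef}\\
\mu_z+\mu=\cL U+\kappa U_z,\label{eq:mueq}\\
\mu\ge\Lambda\bigl(U(X,z+8\delta)-U(X,z-8\delta)\bigr).\label{eq:gain}
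\end{gather}
The function $m=\mu+\abs{\hat c}^2W_z$ satisfies
\begin{equation}\label{eq:m}
\abs{m_z}\le m+C(U_z+W_z).
\end{equation}
\end{lemma}

\begin{proof}
Fix $(X,z)$, and write $E=E_{X,z}$ and $k=U(X,z)$. Let $g$ be smooth and strictly increasing. The set $E_{X',z}$ minimizes $\int\rho(X'-Y)g(v(Y))\,dY$ among sets of $\rho_{X'}$-measure $e^z$. Comparing with $E+X'-X$ gives
\[
\cI_g(X',z)\le\int_E\rho(X-Y)\,g\bigl(v(Y+X'-X)\bigr)\,dY,
\]
with equality at $X'=X$. The right-hand side is $C^1$ in $X'$ and $C^2$ in its spatial part. Thus, wherever $\cI_g$ is differentiable,
\[
D\cI_g=\int_E\rho(X-Y)\,Dg(v)\,dY=-\int D\rho(X-Y)\bigl(g(k)-g(v)\bigr)^+\,dY .
\]
The last expression is Lipschitz in $(X,z)$, so $\cI_g$ is $C^{1,1}$ in $X$. Comparing second derivatives, we find $\Delta\cI_g\le\int_E\rho(X-Y)\Delta g(v)\,dY$ a.e. Each component of $f$ is a difference of two such functions $g$. Therefore
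\begin{equation}\label{eq:super}
\partial_t\cI_{\mathrm{id}}+\nabla\cdot\cI_f-\Delta\cI_A\ge\int_E\rho(X-Y)\,\cL v(Y)\,dY .
\end{equation}

Insert \eqref{eq:v}. With $Y'=Y+\zeta$ we have the identity
\begin{multline*}
\one_E(Y)\bigl(v(Y')-v(Y)\bigr)=(k-v(Y))^+-(k-v(Y'))^+\\
+\abs{\one_E(Y)-\one_E(Y')}\abs{v(Y')-k}.
\end{multline*}
Integrate it against $\rho(X-Y)J(\zeta)$. Since $\abs{J*\rho-\rho}\le C\ell^2\rho$, the first two terms contribute at least $-C\ell^2\Psi(X,k)$. In the last term keep only the pairs in $E\times E_{X,z+8\delta}^c$ and in $E^c\times E_{X,z-8\delta}$. By Lemma \ref{lem:iso}, with $\iota\ell=8\delta$, they contribute at least
\[
8\delta e^z\bigl(U(X,z+8\delta)-U(X,z-8\delta)\bigr).
\]
So, if we put $\kappa=C\ell^2/h$ and define $\mu$ by \eqref{eq:mudef}, then \eqref{eq:super} gives \eqref{eq:gain}.

Since $\partial_z[\Psi(X,U)]=e^zU_z$, differentiating \eqref{eq:mudef} in $z$ gives \eqref{eq:mueq}. The bound \eqref{eq:m} follows from \eqref{eq:mueq} and \eqref{eq:transport}, because $0\le\mu\le m$ and $\kappa\le1$.
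\end{proof}

\subsection{Regularization}
Let $\nu=d+3$. Let $\phi_1(X)$ and $\phi_2(z)$ be the probability densities proportional to $(1-\abs X^2/\delta^2)_+^\nu$ and $(1-z^2/\delta^2)_+^\nu$. A bar denotes convolution with $\phi=\phi_1\phi_2$. Define
\[
V=A^{-1}(\bW),\qquad P=\partial_z\bW=\phi*W_z\ge0 .
\]
By \eqref{eq:cone}, both $V$ and $\bU$ lie between $U(X,z-2\delta)$ and $U(X,z+2\delta)$. By \eqref{eq:transport},
\begin{equation}\label{eq:Vtransport}
\begin{gathered}
|D\bW|\le P,\qquad DV=-(c+\mathcal O(\delta))V_z,\\
D\overline{g(U)}=-c\,\partial_z\overline{g(U)}+\mathcal O(\delta\bU_z)\quad\text{if }\abs{g'}\le1 .
\end{gathered}
\end{equation}
In particular $\bW$ and $V$ also satisfy \eqref{eq:cone}.

Put $z_*=\log(1/2)$, and fix a point $Z_0=(X_0,z_0)$ with $z_0\le z_*$. Define
\begin{gather*}
k_\pm=U(X_0,z_0\pm4\delta),\qquad\omega=\omega(Z_0)=k_+-k_-,\\
P_0=\frac{A(k_+)-A(k_-)}{\delta},\qquad\beta=\abs{\hat c(Z_0)}^2+\delta,
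\end{gather*}
and let $Q_j=\{\abs{X-X_0}\le j\delta,\ \abs{z-z_0}\le j\delta\}$. By \eqref{eq:cone}, for $\abs{X-X_0}\le2\delta$ there is an interval $I(X)$ with
\begin{equation}\label{eq:IX}
\begin{gathered}
{}[z_0-2\delta,z_0+2\delta]\subset I(X)\subset[z_0-6\delta,z_0+6\delta],\\
\int_{I(X)}U_z\,dz=\omega,\qquad\int_{I(X)}W_z\,dz=\delta P_0 .
\end{gathered}
\end{equation}
From $A'\le1/h$ and \eqref{eq:gain} we get
\begin{equation}\label{eq:floor}
\delta^2P_0\le\Lambda\omega\le\mu\ \text{ on }Q_2,\qquad\text{and hence}\qquad\delta^2P_0\le\Lambda\omega\le\bmu\ \text{ on }Q_1 .
\end{equation}
Placing derivatives on $\phi$, and using \eqref{eq:transport} and \eqref{eq:IX}, we also have on $Q_1$
\begin{equation}\label{eq:crude}
P+\delta\abs{D_{X,z}P}+\delta|\nabla^2\bW|+\delta^2|\partial_z\nabla^2\bW|\le CP_0 .
\end{equation}
The next lemma improves the bound on $\nabla^2\bW$. It is what allows $\mu$ to absorb the error in the diffusive flux.

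\begin{lemma}\label{lem:hessian}
\begin{itemize}
\item[(i)] If $K$ is a cell with $\{t\}\times K\times\{z\}\subset Q_1$, then
\[
\sup_K|\nabla^2\bW(t,\cdot,z)|^2\le C\delta^{-2}P_0\,\avg_K\bmu(t,\cdot,z).
\]
\item[(ii)] At a point of $Q_1$ where $P\le P_0/48$, we have $\beta^2P_0\le C\bmu$.
\item[(iii)] If $(t,x,z)$ and $(t,x',z)$ belong to $Q_1$, then
\[
|\nabla^2\bW(t,x,z)|\le C\delta^{-1}\Bigl(\sqrt{\beta^2P_0\,P(t,x',z)}+\beta^2P_0\Bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $\hat c_*=\hat c(Z_0)$. At all points considered, $\abs{\hat c-\hat c_*}\le C\delta$. For a.e.\ $X$ with $\abs{X-X_0}\le2\delta$, let $m^*$ be the supremum of $m(X,\cdot)$ over $I(X)$. By \eqref{eq:m} and \eqref{eq:IX},
\begin{equation}\label{eq:mosc}
\begin{gathered}
\int_{I(X)}\abs{m_z}\,dz\le12\delta m^*+C(\omega+\delta P_0),\\
m\ge\tfrac12m^*-C(\omega+\delta P_0)\quad\text{on }I(X).
\end{gathered}
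\end{equation}

(i) Convolve in $z$ only, and put $H(X)=(\phi_2*\nabla^2W)(X,z)$ and $\mu_2(X)=(\phi_2*\mu)(X,z)$. We claim that
\begin{equation}\label{eq:H}
\abs H^2\le C\delta^{-2}P_0\,\mu_2 .
\end{equation}
By \eqref{eq:transport}, $H=\hat c_*\otimes\hat c_*\,(\phi_2'*W_z)+\mathcal O(P_0)$. So $\abs H\le CP_0/\delta$, which proves \eqref{eq:H} if $\mu_2\ge P_0$.

Suppose instead that $\mu_2<P_0$. Then $\omega\le\mu_2\le P_0$ by \eqref{eq:floor}. Since $\phi_2*m\le\mu_2+CP_0$, \eqref{eq:mosc} gives $m^*\le CP_0$. Now
\[
\abs H\le\abs{\phi_2'*(\abs{\hat c}^2W_z)}+CP_0=\abs{\phi_2'*(m-\mu)}+CP_0\le\abs{\phi_2'}*\mu+C(P_0+\omega/\delta).
\]
Since $(\phi_2')^2\le C\delta^{-3}\phi_2$ and $\mu\le m^*$, the Cauchy--Schwarz inequality gives $(\abs{\phi_2'}*\mu)^2\le C\delta^{-2}\mu_2m^*$. Also $P_0^2\le\delta^{-2}P_0\mu_2$ by \eqref{eq:floor}, and $\omega^2\le P_0\mu_2$. This proves \eqref{eq:H}.

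Next fix $X$, and put $\psi(x)=(1-\abs{(t,x)-X}^2/\delta^2)_+$. Let $\psi$ attain its maximum $s$ over $\overline K$ at $x^*$. Since $\Lip(\psi)\le2/\delta$, we have $\psi\ge s/2$ on the set $x^*+\frac s4(K-x^*)\subset\overline K$. Hence $\avg_K\psi^\nu\ge s^{\nu+d}/C\ge s^{2\nu}/C$, that is,
\[
\sup_{x\in K}\phi_1((t,x)-X)^2\le C\delta^{-d-1}\avg_{x\in K}\phi_1((t,x)-X).
\]
As $\nabla^2\bW=\phi_1*H$, the Cauchy--Schwarz inequality gives $\sup_K|\nabla^2\bW|^2\le C\avg_K\phi_1*\abs H^2$. Now (i) follows from \eqref{eq:H}.

(ii) Since $\mu\ge0$, \eqref{eq:IX} gives $m^*\ge(\abs{\hat c_*}^2-C\delta)P_0/12$. By \eqref{eq:mosc},
\[
\bmu=\overline m-\overline{\abs{\hat c}^2W_z}\ge\abs{\hat c_*}^2\bigl(P_0/24-P\bigr)-C(\omega+\delta P_0).
\]
If $P\le P_0/48$, it follows that $\beta P_0\le C(\bmu+\delta P_0)$. Multiply by $\beta\le2$. Then use $C\beta\delta\le\beta^2/2+C^2\delta^2$ and \eqref{eq:floor}.

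(iii) We have $\delta\abs{\partial_z\phi}\le C\phi^{1-1/\nu}\delta^{-(d+2)/\nu}$. By H\"older's inequality, $\delta\abs{\partial_z\phi}*W_z\le CP^{1-1/\nu}P_0^{1/\nu}$ on $Q_1$. Since $\abs{\hat c}^2\le C\beta$ and $\beta\ge\delta$, \eqref{eq:transport} yields
\[
|\nabla^2\bW|\le C\beta\delta^{-1}P^{1-1/\nu}P_0^{1/\nu},\qquad\abs{\nabla P}\le C\beta^{1/2}\delta^{-1}P^{1-1/\nu}P_0^{1/\nu}.
\]
The second bound implies $P(t,x,z)^{1/\nu}\le P(t,x',z)^{1/\nu}+C\beta^{1/2}P_0^{1/\nu}$. Insert this in the first, and use $P\le CP_0$ and $\nu\ge3$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The core of the proof is the following bound for the functional \eqref{eq:Theta}.

\begin{proposition}\label{prop:core}
There are $\Lambda$, $h_0$ and $C$, depending only on $d$ and $\vartheta$, with the following property. Assume {\rm(N1)}, {\rm(N2)} and $h\le h_0$. Let $v$ be as in \eqref{eq:v}, and let $u_h$ be any bounded integrable solution of \eqref{eq:scheme} on $[t_1,t_2]$. Then
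\[
\Theta(t_2)\le Ce^{Ch(t_2-t_1)}\Bigl(\Theta(t_1)+\int_{t_1}^{t_2}\norm{(\rho*\abs\Sigma)(t)}_1\,dt\Bigr).
\]
\end{proposition}

\subsection{Main error inequality}
We suppress $t$. A subscript $K$ on $V$, $\bW$ or $P$ denotes the value at $x_K$, whereas $\mu_K(z)=\avg_K\bmu(\cdot,z)$. Define
\[
\Theta_K=\int_{-\infty}^{z_*}e^z(u_K-V_K(z))^+\,dz,\qquad z_K=\sup\{z\le z_*:\ V_K(z)<u_K\}\in[-\infty,z_*].
\]
For $x\in K$, the value $V_K(z)$ lies between $U(t,x,z-3\delta)$ and $U(t,x,z+3\delta)$. Hence $\Theta_K$ is comparable to $\Psi(t,x,u_K)$, and
\begin{equation}\label{eq:equiv}
C^{-1}\Theta\le\sum_K\abs K\Theta_K\le C\Theta .
\end{equation}

The functions $\cI_g$ and $\Psi(X,U)$ tend to zero uniformly as $z\to-\infty$. So by \eqref{eq:mudef} the limit $\Sigma_K=\lim_{z\to-\infty}e^z\mu_K(z)$ exists, and $\Sigma_K\le C\avg_K\rho*\abs\Sigma$. Put $\cG_K=e^{z_K}\mu_K(z_K)$, with $\cG_K=\Sigma_K$ if $z_K=-\infty$. Finally let
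\[
\Phi_{KL}(z)=\avg_{\sigma_{KL}}\bigl(f(V)-\nabla\bW\bigr)(\cdot,z)\cdot\bn_{KL}.
\]
In the second case of (N2), the term $\nabla\bW$ is omitted here.

\begin{lemma}\label{lem:cell}
For a.e.\ $t$,
\begin{multline*}
\abs K\Theta_K'\le\sum_L\abs{\sigma_{KL}}\int_{-\infty}^{z_K}e^z\bigl(\Phi_{KL}(z)-G_{KL}(u_K,u_L)\bigr)\,dz\\
+\abs K\bigl(-\tfrac14\cG_K+C_\Lambda h\Theta_K+\Sigma_K\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
For $x\in K$ put
\[
\mathbf q=\bigl(V_K-\bU,\ f(V)-\overline{f(U)}\bigr)\in\R^{d+1},\qquad\tilde\mu=\bmu-c\cdot\mathbf q .
\]
Then $\abs{\mathbf q}\le2\omega$, where $\omega=\omega(t,x,z)$. So $\tilde\mu\ge\bmu/2$ by \eqref{eq:floor}. By \eqref{eq:Vtransport}, the space-time divergence of $\mathbf q$ in $K$ equals
\[
-c\cdot\mathbf q_z+\mathcal O\bigl(\delta(\partial_zV_K+V_z+\bU_z)\bigr).
\]
Mollify \eqref{eq:mueq}, and recall that $\abs{c_z}\le2$. We obtain
\begin{equation}\label{eq:Veq}
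\begin{gathered}
\partial_tV_K+\nabla\cdot\bigl(f(V)-\nabla\bW\bigr)=e^{-z}\partial_z(e^z\tilde\mu)+\cR,\\
\abs\cR\le C\omega+C_\Lambda h\bigl(\partial_zV_K+V_z+\bU_z\bigr).
\end{gathered}
\end{equation}
In the second case of (N2), \eqref{eq:crude} gives $|\Delta\bW|\le CP_0/\delta\le C\omega$, and we include this term in $\cR$.

Suppose $z_K>-\infty$, so that $V_K(z_K)\le u_K$. Let $g(z)$ be Lipschitz and nondecreasing, and lie between $U(t,x,z-4\delta)$ and $U(t,x,z+4\delta)$. Then $g(z_K)\le u_K+\omega(t,x,z_K)$ and $g(z)\ge V_K(z-7\delta)$. Therefore
\[
\int_{-\infty}^{z_K}e^zg'(z)\,dz=\int_{-\infty}^{z_K}e^z\bigl(g(z_K)-g(z)\bigr)\,dz\le e^{z_K}\omega(t,x,z_K)+2\Theta_K .
\]
This applies to $V_K$, $V$ and $\bU$. It also applies to $U(t,x,\cdot+s)$ for $\abs s\le4\delta$, and $\omega=\int_{-4\delta}^{4\delta}U_z(t,x,z+s)\,ds$. By \eqref{eq:floor}, for small $h$,
\[
\avg_K\int_{-\infty}^{z_K}e^z\abs\cR\,dz\le C_\Lambda h(\cG_K+\Theta_K)\le\tfrac14\cG_K+C_\Lambda h\Theta_K .
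\]

The function $\Theta_K$ is Lipschitz in $t$. Where it is differentiable,
\[
\Theta_K'=\int_{-\infty}^{z_K}e^z\partial_t(u_K-V_K)\,dz .
\]
Indeed, with $z_K$ frozen, $\int_{-\infty}^{z_K}e^z(u_K-V_K)\,dz$ touches $\Theta_K$ from below. Insert \eqref{eq:scheme} and the integral of \eqref{eq:Veq} over $K$. The term containing $\tilde\mu$ contributes at most $\abs K(\Sigma_K-\frac12\cG_K)$, and the lemma follows. If $z_K=-\infty$, then $\Theta_K'=0$ and the claim is clear.
\end{proof}

\subsection{Bounding the face terms}
Fix neighbours $K,L$ and finite levels $p<q\le z_*$. Write $\sigma=\sigma_{KL}$ and $\bn=\bn_{KL}$, and put
\[
\mathcal B=h_Ke^p\mu_K(p)+h_Le^q\mu_L(q).
\]

\begin{estimate}\label{est:conv}
We have
\[
\int_p^qe^s\Bigl(F_{KL}(V_K(p),V_L(q))-\avg_\sigma f(V(\cdot,s))\cdot\bn\Bigr)\,ds\le\frac C\Lambda\mathcal B .
\]
\end{estimate}

\begin{proof}
Let $x\in\sigma$ and $k=V(x,s)$. By monotonicity and consistency,
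\[
F_{KL}(V_K(p),V_L(q))-f(k)\cdot\bn\le(V_K(p)-k)^++(k-V_L(q))^+ .
\]
Since $k\ge V_K(s-h_K)$, the first term vanishes for $s\ge p+h_K$. For the remaining $s$ it is at most $\omega(t,x_K,p)$, which is at most $\mu_K(p)/\Lambda$ by \eqref{eq:floor}. The second term is treated in the same way.
\end{proof}

\begin{estimate}\label{est:diff}
Assume {\rm(M2)}. If $\Lambda$ is large enough, then
\[
\int_p^qe^s\Bigl(\avg_\sigma\nabla\bW(\cdot,s)\cdot\bn-\frac{\bW_L(q)-\bW_K(p)}{d_{KL}}\Bigr)\,ds\le\frac C\Lambda\mathcal B .
\]
\end{estimate}

\begin{proof}
Let $\eta=h_K+h_L$. It is comparable to $h_K$, $h_L$ and $d_{KL}$, and $d_{KL}\le\eta$. The left-hand side equals $\int_p^qe^sR(s)\,ds-\cD$, where
\begin{align*}
R(s)&=\avg_\sigma\nabla\bW(\cdot,s)\cdot\bn-\frac{\bW_L(s)-\bW_K(s)}{d_{KL}},\\
\cD&=\frac1{d_{KL}}\int_p^qe^s\bigl(\bW_K(s)-\bW_K(p)+\bW_L(q)-\bW_L(s)\bigr)\,ds\ge0 .
\end{align*}
By (M2) and \eqref{eq:Vtransport}, and by Taylor expansion about a point of $\sigma$,
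\begin{equation}\label{eq:R}
\abs{R(s)}\le\avg_\sigma P(\cdot,s)+\avg_{[x_K,x_L]}P(\cdot,s),\qquad\abs{R(s)}\le C\eta\sup_{K\cup L}|\nabla^2\bW(\cdot,s)| .
\end{equation}

\emph{Interior levels.} Suppose that $p'=p+10\eta<q'=q-10\eta$. The function $g(s)=\bW_L(q)-\bW_L(s)$ is nonincreasing, and $\int_p^qe^sg\,ds\le\eta\cD$. Let $\abs{x-x_L}\le\eta$. By \eqref{eq:cone} for $\bW$ we have $\bW(x,q')-\bW(x,s)\le g(s-\eta)$. An integration by parts gives
\[
\int_{p'}^{q'}e^sP(x,s)\,ds\le e^{p'}g(p+9\eta)+\int_{p'}^{q'}e^sg(s-\eta)\,ds\le\Bigl(\frac{e^{10\eta}}9+\eta e^\eta\Bigr)\cD\le\frac\cD4 .
\]
By the first bound in \eqref{eq:R}, $\int_{p'}^{q'}e^s\abs R\,ds\le\cD/2$.

\emph{Levels near an end.} Put $p_1=\min\{q,p+10\eta\}$. We claim that
\begin{equation}\label{eq:end}
\int_p^{p_1}e^s\abs R\,ds\le\frac C\Lambda(\cD+\mathcal B).
\end{equation}
The same argument applies to the levels within $10\eta$ of $q$, so the estimate follows from \eqref{eq:end} when $\Lambda$ is large.

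Let $\uP(s)=\min\{P_K(s),P_L(s)\}$. Restricting the integral in $\cD$ to $[p,p_1]$ shows that
\[
\cD_0:=\frac{p_1-p}\eta\int_p^{p_1}\uP\,ds\le e^{-p}\cD .
\]
Put $\mu_*=\mu_K(p)$ if $p_1<q$, and $\mu_*=\mu_K(p)+\mu_L(q)$ if $p_1=q$. In both cases $\eta e^p\mu_*\le C\mathcal B$. We show that, for $p\le s\le p_1$,
\begin{equation}\label{eq:Rfine}
\abs{R(s)}\le\frac C\Lambda\Bigl(\sqrt{\mu_*\uP(s)}+\mu_*+\frac{p_1-p}\eta\,\uP(s)\Bigr).
\end{equation}
This implies \eqref{eq:end}, since $\int_p^{p_1}\sqrt{\mu_*\uP}\,ds\le\sqrt{\eta\mu_*\cD_0}$.

Take $Z_0=(t,x_K,p)$. The box $\{t\}\times\overline{K\cup L}\times[p,p_1]$ lies in $Q_1$. By \eqref{eq:crude}, on this box $\abs{P-P(Z_0)}\le CP_0/\Lambda\le P_0/192$. There are two cases.

If $P(Z_0)\le P_0/96$, then $P\le P_0/48$ on the box. Averaging Lemma \ref{lem:hessian}(ii) over $K$ gives $\beta^2P_0\le C\mu_K(p)$. Now \eqref{eq:Rfine} follows from \eqref{eq:R} and Lemma \ref{lem:hessian}(iii), with $x'=x_K$ and $x'=x_L$.

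If $P(Z_0)>P_0/96$, then $P_0\le192\uP$ on $[p,p_1]$. When $p_1<q$ we have $p_1-p=10\eta$, and \eqref{eq:Rfine} follows from $|\nabla^2\bW|\le CP_0/\delta$. When $p_1=q$, apply Lemma \ref{lem:hessian}(i) to $K$ at level $p$ and to $L$ at level $q$. Together with \eqref{eq:crude} this gives, on the box,
\[
|\nabla^2\bW|\le C\delta^{-1}\sqrt{P_0\mu_*}+C\delta^{-2}(q-p)P_0 .
\]
Again \eqref{eq:Rfine} follows from \eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Sum Lemma \ref{lem:cell} over $K$. For $x\in K$, the integral $\int_{-\infty}^{z_*}e^z(\abs{V_K}+\abs{\partial_tV_K}+\abs{\Phi_{KL}})\,dz$ is at most a mesh-dependent multiple of $(\rho*\abs v)(t,x)$. Hence all the series converge absolutely; for $\sum\abs K\cG_K$ this is seen from the lemma itself.

Group the flux terms by faces. A face with $z_K=z_L$ contributes nothing. If $z_K<z_L$, the contribution is
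\[
\abs{\sigma_{KL}}\int_{z_K}^{z_L}e^s\bigl(G_{KL}(u_K,u_L)-\Phi_{KL}(s)\bigr)\,ds .
\]
For finite $p\in[z_K,z_L)$ we have $u_K\le V_K(p)$ and $u_L\ge V_L(z_L)$. By monotonicity, $G_{KL}(u_K,u_L)\le G_{KL}(V_K(p),V_L(z_L))$. Apply Estimates \ref{est:conv} and \ref{est:diff} with $q=z_L$ and $p\downarrow z_K$. The contribution is then at most $C\Lambda^{-1}\abs{\sigma_{KL}}(h_K\cG_K+h_L\cG_L)$. By (M1), the sum over all faces is at most $C\Lambda^{-1}\sum\abs K\cG_K$.

Fix $\Lambda$ so large that $C/\Lambda\le1/4$, and then fix $h_0$. We obtain
\[
\frac d{dt}\sum_K\abs K\Theta_K\le Ch\sum_K\abs K\Theta_K+C\norm{(\rho*\abs\Sigma)(t)}_1 .
\]
Gronwall's inequality and \eqref{eq:equiv} finish the proof.
\end{proof}

\subsection{The estimate on one time interval}
From now on $\Lambda$ is fixed, so that $\ell^2/h\le Ch$. We construct a suitable $v$ and compare it with exact solutions.

\begin{proposition}\label{prop:block}
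There are $h_0$ and $C_0$, depending only on $d$ and $\vartheta$, with the following property. Assume {\rm(N1)}, {\rm(N2)} and $h\le h_0$. Let $\lambda\ge1$, $T=\lambda/h$ and $r\ge C_0\lambda$, and let $u_0,w_0\in L^1\cap L^\infty$ satisfy $u_0^{[r]}\le w_0$. Then every bounded integrable solution $u_h$ of \eqref{eq:scheme} on $[T,2T]$ satisfies, for $T\le t\le2T$,
\[
\norm{(u_h(t)-S_tw_0)^+}_1\le\norm{(u_h(T)-S_Tu_0)^+}_1+e^{-\lambda}\norm{w_0-u_0}_1 .
\]
\end{proposition}

\begin{proof}
Let $\Gamma\ge1$ be a constant, to be chosen at the end. The constants $C$ do not depend on it. We assume $h\le1/(8\Gamma)$, so that $\Gamma\lambda\le T/8$, and we take $C_0$ to be a large multiple of $\Gamma^2$.

With $\cN$ and $g_i$ from Lemma \ref{lem:between}, put $w_i(t)=S_{\max\{t,T/4\}}g_i$ for $t\in\R$. By Lemma \ref{lem:known} and $T\ge1/h$,
\begin{equation}\label{eq:wi}
\|w_i^\xi(t)-w_i(t)\|_1\le C\cN\abs\xi/r,\qquad\norm{\cL w_i(t)}_1\le C\cN\,\one_{t<T/4}.
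\end{equation}
Also $w_1\le w_2\le w_3$ and $\norm{w_3(t)-w_1(t)}_1\le\cN$. By Lemma \ref{lem:discrete} and Jensen's inequality, we may assume that $u_h(T)=\Pi S_Tu_0$. Since $u_0(\cdot+y)\le g_1$ for $\abs y\le h$, we then have $u_h(T)\le w_1(T)$. As $g_3\le w_0$, it suffices to prove that $\norm{(u_h(t)-w_3(t))^+}_1\le e^{-\lambda}\cN$.

\emph{Step 1: construction of $v$.} We solve
\[
\cL v=h^{-1}(J*v-v)\ \text{ for }t>T/2,\qquad v=w_2\ \text{ for }t\le T/2 .
\]
Consider the functions $v\in C(\R;L^1)$ that equal $w_2$ for $t\le T/2$ and are bounded in $L^1$ and $L^\infty$ by the norms of $g_2$. Map $v$ to the solution $\tilde v$ of $\cL\tilde v+h^{-1}\tilde v=h^{-1}J*v$ with the same values for $t\le T/2$. This map preserves the class.

Let $\kappa_1=C_1h$, with $C_1$ fixed in Step 2. By \eqref{eq:kato}, in the metric $\sup_te^{-\kappa_1t}\norm{\cdot}_1$ the map has Lipschitz constant at most
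\begin{equation}\label{eq:contr}
\frac{\cosh(\kappa_1\ell)}{1+\kappa_1h}<1
\end{equation}
for small $h$. Let $v$ be its fixed point. Since $J*v$ is Lipschitz, $v$ has the regularity required in \eqref{eq:v}, and $\Sigma=0$ for $t>T/2$.

\emph{Step 2: comparison with $w_1$ and $w_3$.} Let
\[
N(t,\xi)=\|(w_1^\xi-v)^+(t)\|_1+\|(v-w_3^\xi)^+(t)\|_1 .
\]
If $t\le T/2$ and $\abs\xi>\Gamma\lambda$, then \eqref{eq:wi} and $r\ge\Gamma\lambda$ give
\begin{equation}\label{eq:Ninit}
N(t,\xi)\le C\cN e^{(\abs\xi-\Gamma\lambda)/2}.
\end{equation}
The same bound holds for $T/2-1\le t\le T/2$ and $\abs\xi\le\Gamma\lambda$. Indeed, in that case $t$ and $t+\xi_0$ are at least $T/4$, so that $(\sqrt{t+\xi_0}-\sqrt t)^2/h\le\Gamma^2\lambda$. Moreover $g_1(\cdot+\hat\xi)^{[r/16]}\le g_2$ and $g_2^{[r/16]}\le g_3(\cdot+\hat\xi)$, and $g_2$ and these translates lie between $u_0$ and $w_0$. Lemma \ref{lem:shift} gives $N\le C\cN\exp(C\Gamma^2\lambda-r/128)$, which suffices by the choice of $C_0$.

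For $t>T/2$, \eqref{eq:kato} and \eqref{eq:wi} yield
\[
\partial_tN\le h^{-1}\int J(\zeta)\bigl(N(t+\zeta_0,\xi-\zeta)-N(t,\xi)\bigr)\,d\zeta+C\cN\,\one_{t+\xi_0<T/4}.
\]
Consider the barrier
\[
\widetilde N(t,\xi)=C_2\,\cN\exp\bigl(\kappa_1(t-T/2)+(\langle\xi\rangle-\Gamma\lambda)/2\bigr).
\]
Since $J$ is even and $\kappa_1\le1$, the integral term for $\widetilde N$ is at most $C\ell^2h^{-1}\widetilde N$. For $C_1$ large, this is at most $\partial_t\widetilde N-h\widetilde N$. If $t>T/2$ and $t+\xi_0<T/4$, then $\abs\xi\ge T/4$, and so $h\widetilde N\ge C_2\cN he^{T/16}\ge C_2\cN/16$.

Thus, for $C_2$ large, $\widetilde N$ satisfies the reverse inequality, and it dominates $N$ for $T/2-1\le t\le T/2$. By Duhamel's formula, the finite number
\[
\sup_{t\ge T/2-1,\ \xi}e^{-\kappa_1t}(N-\widetilde N)^+
\]
is at most \eqref{eq:contr} times itself. Hence $N\le\widetilde N$ for $t\ge T/2-1$.

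For $T\le t\le2T$ we use this bound when $t+\xi_0\ge T/2$, and \eqref{eq:Ninit} otherwise. Since $\kappa_1\le1/4$ and $\kappa_1T=C_1\lambda$, we get
\begin{equation}\label{eq:Navg}
\int\rho(\xi)N(t+\xi_0,-\xi)\,d\xi\le C\cN e^{C\lambda-\Gamma\lambda/2}.
\end{equation}

\emph{Step 3: conclusion.} For $t\le T/2+1$ we have $\norm{v(t)-w_2(t)}_1\le N(t,0)+\cN\le C\cN$. With \eqref{eq:wi} this gives $\norm{\Sigma(t)}_1\le C\cN/h$ for $t\le T/2$. Therefore
\[
\int_T^{2T}\norm{(\rho*\abs\Sigma)(t)}_1\,dt\le C\cN h^{-1}e^{-T/4}\le C\cN e^{-\Gamma\lambda}.
\]
Since $u_h(T)\le w_1(T)$, the value $\Theta(T)$ is bounded by \eqref{eq:Navg}. Proposition \ref{prop:core} now gives $\Theta(t)\le C\cN e^{C\lambda-\Gamma\lambda/2}$ on $[T,2T]$. Finally, average the inequality
\[
\norm{(u_h-w_3)^+(t)}_1\le\|(u_h-v^\xi)^+(t)\|_1+N(t+\xi_0,-\xi)
\]
against $\rho(\xi)$. The result is at most $C\cN e^{C\lambda-\Gamma\lambda/2}$, and this is at most $e^{-\lambda}\cN$ for $\Gamma$ large.
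\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:main}}\label{sec:conclude}
The substitution $u\mapsto-u$ exchanges the two estimates, so we prove the first. We may assume that its right-hand side is finite. The estimate for one radius implies it for all larger radii. By doubling $C$, we may therefore assume that $b>0$ and $a>\Lip(A)$.

We first reduce to regular $f$ and $A$. Mollify $f$, mollify $F_{KL}$ along the diagonal direction $(1,1)$, and replace $A$ by its mollification plus $\eps u$. Subtract constants so that $f(0)=0$ and $A(0)=0$. The flux remains monotone and consistent. As the regularization is removed, the exact solutions converge in $L^1_{\mathrm{loc}}$, and the numerical solutions converge by Lemma \ref{lem:discrete}. The estimate passes to the limit by Fatou's lemma.

If $A\equiv0$, we add $\eps u$ in the equation only, and not in the method. Only finitely many rescalings are used below, and they do not depend on $\eps$. For small $\eps$ the second case of (N2) holds in each of them.

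Put $\Xi(\tau)=b\tau+\sqrt{\lambda a\tau}$, and define $\tau_0$ by $\Xi(\tau_0)=\lambda h/h_0^2$. For $\tau\ge\tau_0$ introduce new variables by
\[
x=\alpha x',\qquad t=\frac{\alpha\tau}{\Xi(\tau)}\,t',\qquad\alpha=\sqrt{h\,\Xi(\tau)/\lambda}.
\]
The new mesh size is $h'=h/\alpha\le h_0$, and the time $\tau$ becomes $T=\lambda/h'$. The fluxes are multiplied by $\tau/\Xi(\tau)\le1/b$. The function $A$ is multiplied by $\tau/(\alpha\Xi(\tau))\le1/(ah')$. So (N1) holds.

In the original variables write
\[
\mathcal E(t,s)=\bigl\|\bigl(u_h(t)-S_tu_0^{[s]}\bigr)^+\bigr\|_1,\qquad\cN(s)=\int\bigl(u_0^{[s]}-u_0\bigr)\,dx .
\]
Apply Proposition \ref{prop:block} to the data $u_0^{[s]}$ and $u_0^{[s+s_\tau]}$, where $s_\tau=C_0\sqrt{\lambda h\,\Xi(\tau)}$. This gives
\begin{equation}\label{eq:step}
\mathcal E(t,s+s_\tau)\le\mathcal E(\tau,s)+e^{-\lambda}\bigl(\cN(s+s_\tau)-\cN(s)\bigr),\qquad\tau\le t\le2\tau .
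\end{equation}

For the initial interval use the scaling with $\tau=\tau_0$, so that $h'=h_0$ and $T=\lambda/h_0$. In the new variables choose $s=C_3\lambda$ with $C_3\ge C_0$ so large that Lemma \ref{lem:shift}, with radius $s$, gives the bound $e^{-\lambda}\cN$ for all pairs of times in $[0,2T]$. We have $u_h(0)\le u_0^{[s]}$. Lemma \ref{lem:shift} then gives
\[
\bigl\|\bigl(u_h(0)-S_Tu_0^{[2s]}\bigr)^+\bigr\|_1\le e^{-\lambda}\bigl(\cN(2s)-\cN(s)\bigr).
\]
Proposition \ref{prop:block}, applied to $u_h(\cdot-T)$, gives for $0\le t\le T$
\[
\bigl\|\bigl(u_h(t)-S_{T+t}u_0^{[3s]}\bigr)^+\bigr\|_1\le e^{-\lambda}\bigl(\cN(3s)-\cN(s)\bigr).
\]
A second use of Lemma \ref{lem:shift} yields $\mathcal E(t,4s)\le e^{-\lambda}\cN(4s)$. In the original variables this reads
\[
\mathcal E(t,s_0)\le e^{-\lambda}\cN(s_0)\qquad\text{for }0\le t\le\tau_0,\quad s_0=4C_3\lambda h/h_0 .
\]

Now apply \eqref{eq:step} successively with $\tau=2^j\tau_0<t$. The right-hand sides telescope. Since $\Xi(\tau/2)\le\Xi(\tau)/\sqrt2$, the radii add up to at most $s_0+C\sqrt{\lambda h\,\Xi(t)}\le r_\lambda(t)$. This proves Theorem \ref{thm:main}.\qed

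\section{Proofs of Theorem \ref{thm:point} and the corollaries}\label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{thm:point}]
By symmetry it suffices to prove the upper bound. After a translation of the state variable, $0\le u_0\le M$. Fix a cell $K$, and let $j=\lceil h^{-3n}\rceil$. Let $\tilde u_0$ equal $u_0$ in the ball $B(x_K,(j+1)h)$ and vanish outside it, and let $\tilde u_h$ be the corresponding numerical solution.

For $i\le j$ let $e_i(t)$ be the maximum of $\abs{u_L-\tilde u_L}$ over the cells that can be reached from $K$ in at most $i$ steps between neighbours. Then $e_i(0)=0$ and $e_j\le M$. By \eqref{eq:scheme} and $h_L\ge h^n$, we have $e_i(t)\le Ch^{-2n}\int_0^te_{i+1}\,ds$ for $i<j$. Hence, for small $h$,
\[
\abs{u_K(t)-\tilde u_K(t)}\le M\,(CTh^{-2n})^j/j!\le Mh^n/2 .
\]

Apply Theorem \ref{thm:main} to $\tilde u_0$, with $\lambda=(4nd+n+1)\abs{\log h}$ and $r=r_\lambda(T)$. We may take $a=0$ if $A\equiv0$. Then $r+h\le r_h$ for a suitable $C$. By comparison and translation invariance,
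\[
\esssup_KS_t\tilde u_0^{[r]}\le\essinf_KS_tu_0^{[r_h]}=:k .
\]
Therefore
\[
\abs K\,(\tilde u_K(t)-k)^+\le e^{-\lambda}\|\tilde u_0^{[r]}-\tilde u_0\|_1\le CMh^{-3nd}e^{-\lambda}.
\]
Since $\abs K\ge h^{nd}/C$, we get $\tilde u_K(t)\le k+Mh^n/2$ for small $h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L1}]
Let $r=r_1(t)$, let $\varpi$ be the supremum in the statement, and put $g=\varrho_r*u_0$. For $\abs y<r$,
\[
\abs{g(x+y)-u_0(x)}\le C\avg_{\abs{y'}<2r}\abs{u_0(x+y')-u_0(x)} .
\]
So $g$ and $g^{[\pm r]}$ are within $C\varpi$ of $u_0$ in $L^1$. Apply Theorem \ref{thm:main} to $g$ with $\lambda=1$. Then use the $L^1$ contraction property of the equation and of the method.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
(i) The hypothesis gives $u_0(\cdot-r\mathbf e)\le u_0^{[-r]}$ and $u_0^{[r]}\le u_0(\cdot+r\mathbf e)$. Apply Theorem \ref{thm:point} and the comparison principle.

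(ii) The functions $u_0^{[\pm r]}$ have Lipschitz constant at most $\Lip(u_0)$, and they differ from $u_0$ by at most $r\,\Lip(u_0)$. For such data $g$, the value $S_tg(x)$ is the fixed point of the contraction $k\mapsto g(x-tf'(k))$. Hence
\[
\bigl|S_tu_0^{[\pm r]}-u(t)\bigr|\le\frac{r\,\Lip(u_0)}{1-T\,\Lip(u_0)\Lip(f')} .
\]

(iii) Put $E_h=S_tu_0^{[r_h]}-S_tu_0^{[-r_h]}$. It is nondecreasing in $h$ for small $h$, and $\norm{E_h}_1=\mathcal O(r_h)$. By Theorem \ref{thm:point}, $|u^{(i)}(t)-u(t)|\le E_h+Mh^n$ whenever $h^{(i)}\le h$. This proves the first claim. For the second, note that the series $\sum_j2^{j/2}j^{-2}\norm{E_{2^{-j}}}_1$ converges. Thus $E_{2^{-j}}(x)=\mathcal O(2^{-j/2}j^2)$ for a.e.\ $x$.
\end{proof}

\appendix
\section{Well-posedness of the finite volume method}\label{app}

\begin{lemma}\label{lem:discrete}
For bounded initial values, \eqref{eq:scheme} has a unique bounded solution. It obeys the maximum principle, and it depends continuously in the maximum norm on $F_{KL}$ and $A$ under locally uniform convergence, uniform in $K$ and $L$, with bounded Lipschitz constants. If the initial values are integrable, so is the solution. Two bounded integrable solutions satisfy
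\[
\norm{(u_h(t)-w_h(t))^+}_1\le\norm{(u_h(s)-w_h(s))^+}_1,\qquad t\ge s .
\]
\end{lemma}

\begin{proof}
Write \eqref{eq:scheme} as $u_h'+\mathcal A_hu_h=0$. Since $\sum_L\abs{\sigma_{KL}}\bn_{KL}=0$, the operator $\mathcal A_h$ vanishes on constants. Since $\inf h_K>0$, it is Lipschitz on the piecewise constant functions, both in $L^\infty$ and in $L^1$. This gives existence, uniqueness and continuous dependence.

For small $\tau$ the map $\mathcal T=I-\tau\mathcal A_h$ preserves order, constants and integrals. Hence
\[
\int(\mathcal Tu-\mathcal Tw)^+\,dx\le\int\bigl(\mathcal T\max\{u,w\}-\mathcal Tw\bigr)\,dx=\int(u-w)^+\,dx .
\]
The remaining claims follow from the convergence of Euler's method as $\tau\to0$.
\end{proof}

\end{document}
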